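# The rationality of moduli spaces of pointed curves of genus 13

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli space $\mathcal M_{13,n}$ of smooth $n$-pointed curves of genus $13$ is rational for $1\le n\le 5$. We also show that $\mathcal M_{13,6}$ and $\mathcal M_{15,3}$ are uniruled.

## 0. Introduction and notation

Let $\mathcal M_{g,n}$ denote the coarse moduli space of smooth complex curves of genus $g$ with $n$ ordered marked points. Its rationality means that the general pointed curve can be written down in terms of free parameters in exactly one way. This is much stronger than unirationality, and the literature contains far fewer cases of it.

For small $n\ge1$, rationality is proved in [Be] for $g=1$ and in [C–F] for $2\le g\le 5$. Ballico, Casnati and Fontanari [B–C–F] proved it for $g=6$, and obtained unirationality results for $g=8,10,12$. Recently Ríos Ortiz [RO] showed that $\mathcal M_g$ is stably rational for $g\le 10$.

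In higher genus only weaker properties are available. The following table lists the largest $n$ for which they are established in [Ve], [B–V], [Bz], [K–T], [A–B] and [F–V].

| $g$ | 12 | 13 | 14 | 15 | 16 |
|---|---|---|---|---|---|
| unirational | 4 | 3 | 2 | | |
| uniruled | 7 | 4 | 3 | 2 | 0 |

The table cannot go on much further, because $\mathcal M_{19}$ is of general type [Fa]. Our main result is that rationality persists in genus $13$, even for values of $n$ beyond both entries of the table.

**Theorem A.** *The moduli space $\mathcal M_{13,n}$ is rational for $1\le n\le 5$.*

In particular, the universal curve of genus $13$ is a rational variety. The proof rests on a birational equivalence between moduli spaces of different genera:
$$
\mathcal M_{13,n}\approx \mathcal M_{12,n+1}\times\mathbb P^2\quad(1\le n\le4),\qquad 
\mathcal M_{13,5}\approx (\mathcal M_{12,6}/\mathfrak S_2)\times\mathbb P^2 .
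$$
Take a divisor $D$ of degree $6$ supported at the marked points of a curve $C$ of genus $13$. Then $|K_C-D|$ embeds $C$ in a unique intersection of four quadrics in $\mathbb P^6$, on which $C$ moves in a pencil with base scheme $D$. We choose $D$ *non-reduced* at $p_1$. Exactly one member of the pencil is then singular at $p_1$, and this curve of geometric genus $12$ determines the pencil. A similar argument, with a member containing a line, leads from genus $12$ to genus $8$, where Mukai's description [Mu] applies. No machine computation is needed.

Our second result improves the last row of the table.

**Theorem B.** *The moduli spaces $\mathcal M_{13,6}$ and $\mathcal M_{15,3}$ are uniruled.*

Intersections of quadrics in $\mathbb P^6$ were brought into the subject by Verra [Ve] and Bruno–Verra [B–V]. Base points of pencils serve as marked points in [Lg], [Bz] and [A–B]. Rational curves sweeping out a divisor are used to prove uniruledness in [A–B] and [F–V]. The new ingredient here is the distinguished degenerate member, which turns a family of pencils into a birational map.

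### Notation

The ground field is $\mathbb C$. A *curve* is connected, reduced and projective, with at worst nodes, and its genus is the arithmetic one. Divisors are Cartier. A finite scheme is *curvilinear* if its tangent spaces have dimension at most $1$. Birational equivalence is denoted by $\approx$.

The general object in each of our parameter spaces has no non-trivial automorphisms. Hence there is a universal family over a dense open set, and every projective space of the form $\mathbb P(W)$, with $W$ canonically attached to the object, gives a birationally trivial bundle. We often use that a generically injective rational map between irreducible varieties of the same dimension is birational.

## 1. Pencils on intersections of four quadrics

**Definition 1.1.** Let $D$ be an effective divisor on a curve $C$. The pair $(C,D)$ is *admissible* if $h^0(\mathcal O_C(D))=1$ and $\omega_C(-D)$ is very ample with seven sections. We then identify $C$ with its image in $\mathbb P^6$. A *carrier* of $(C,D)$ is a two-dimensional complete intersection $S\supseteq C$ of four quadrics which is smooth at the nodes of $C$.

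Nothing is assumed about the singularities of $S$ elsewhere.

**Proposition 1.2.** *Let $(C,D)$ be admissible with $D$ curvilinear. Let $S$ be a carrier and $\iota\colon I\to\mathcal O_S$ the inclusion of the ideal of $C$. Then $\operatorname{Hom}(I,\mathcal O_S)$ has dimension $2$.*

*Choose a basis $\iota,\psi$, put $\varphi_t=\iota+t\psi$, and let $C_t\subseteq S$ be defined by the ideal $\varphi_t(I)$. For $t$ in a Zariski neighbourhood of $0\in\mathbb A^1$ the following hold.*

1. *The $C_t$ form a flat family of curves, and $\varphi_t$ is an isomorphism from $I$ onto the ideal of $C_t$.*
2. *The subscheme $D\subseteq S$ is a divisor on $C_t$, the pair $(C_t,D)$ is admissible, and $C_t\subseteq\mathbb P^6$ is embedded by $|\omega_{C_t}(-D)|$.*
3. *At a smooth point of $S$, let $f$ generate $I$ and put $h=\psi(f)$. Then $C_t$ has equation $f+th=0$ and $D$ has equations $f=h=0$.*
4. *The curve $C_t$ is smooth for $t\ne0$.*

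*Proof.* The map $\varphi_0$ is injective and $S$ is proper. By the local criterion of flatness, $\varphi_t$ is injective for $t$ near $0$ and the cokernels form a flat family. Being a connected nodal curve is an open condition, so (1) holds.

Since $\omega_S=\mathcal O_S(1)$, we have $\mathcal Ext^1_S(\mathcal O_{C_t},\mathcal O_S)=\omega_{C_t}(-1)$. This gives an exact sequence
$$
0\longrightarrow\mathcal O_S\xrightarrow{\ 1\mapsto\varphi_t\ }\mathcal Hom(I,\mathcal O_S)\longrightarrow\omega_{C_t}(-1)\longrightarrow0 .
$$
Here $h^0(\mathcal O_S)=1$ and $h^1(\mathcal O_S)=0$. For $t=0$ the last term is $\mathcal O_C(D)$, so $\dim\operatorname{Hom}(I,\mathcal O_S)=2$. Consequently $H^0(\omega_{C_t}(-1))$ is spanned by a single section $s_t$ for every $t$ near $0$.

The cokernel of $s_t$ is $\mathcal Hom(I,\mathcal O_S)/(\mathcal O_S\iota+\mathcal O_S\psi)$, which does not depend on $t$. Its annihilator is the ideal of the zero scheme of $s_t$, so that scheme is always $D$. Moreover $h^0(\mathcal O_{C_t}(1))=7$ by Riemann–Roch, and $C_t$ is non-degenerate because $H^0(I(1))=0$. This proves (2). At a smooth point of $S$ the above cokernel is $\mathcal O_S/(f,h)$, which proves (3).

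For (4) it suffices to look near a node $z$ of $C$. By (3) and Bertini's theorem, the general $C_t$ is smooth there away from $D$. If $z\in D$, then $df(z)=0$ and $D$ is curvilinear, so $dh(z)\ne0$. Hence $C_t$ is smooth at $z$ for $t\neq0$. ∎

**Remark 1.3.** By (1), the family of subschemes defined by the non-zero elements of $\operatorname{Hom}(I,\mathcal O_S)$ is unchanged if we start from $C_t\subseteq S$ instead of $C\subseteq S$. We call it the *pencil* of $C$ on $S$. If $C$ has a node, then (3) applied there shows that different values of $t$ give different curves.

## 2. The rationality of two auxiliary spaces in genus 8

For $j=1,3$ put $\mathcal N_j=\mathcal M_{8,5+j}/\mathfrak S_5$. We write its points as $(\Gamma,E,Z)$. Here $Z=z_1+\dots+z_5$ is the sum of the unordered points, while $E=3q$ if $j=1$ and $E=q_1+q_2+q_3$ if $j=3$. Put $M=\omega_\Gamma(-E)$.

A general $\Gamma$ has no $g^1_4$, no $g^2_7$, and finitely many $g^1_5$'s. Each $g^1_5$ has finitely many ramification points. So in both cases a general $E$ is contained in no divisor of a $g^1_5$. Therefore, at a general point of $\mathcal N_j$,
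$$
M\text{ is very ample},\qquad h^0(M)=5,\qquad h^0(M(-Z))=0. \tag{2.1}
$$
By Riemann–Roch the last condition means $h^0(E+Z)=1$. The conditions (2.1) also hold when $E=3z_1$ and $z_1,\dots,z_5$ are general, because $z_1$ is not a Weierstrass point.

Let $V=\mathbb C^6$, let $G\subseteq\mathbb P^{14}$ be the Grassmannian of its two-dimensional quotients, and let $\mathcal E$ be the universal quotient bundle. We use the following theorem of Mukai [Mu].

*A general canonical curve $\Gamma$ of genus $8$ is a transversal section $G\cap\mathbb P^7$. The bundle $\mathcal E|_\Gamma$ is the only stable bundle of rank $2$ with canonical determinant and six independent sections, and $H^0(\mathcal E|_\Gamma)=V$.*

In particular, $\mathcal M_8$ is birational to the quotient by $\operatorname{PGL}(V)$ of the Grassmannian of $7$-planes in $\mathbb P^{14}$.

**Proposition 2.1.** *The varieties $\mathcal N_1\times\mathbb P^2$ and $\mathcal N_3$ are rational. For a general $(\Gamma,E,Z)\in\mathcal N_j$, no non-zero section of $\mathcal E|_\Gamma$ vanishes on $E$.*

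*Proof.* Put $A=\mathbb C[\epsilon]/(\epsilon^3)$ if $j=1$, and $A=\mathbb C^3$ if $j=3$. Let $\mathcal N_A$ parametrize triples $(\Gamma,\alpha,Z)$, where $\alpha\colon\operatorname{Spec}A\to\Gamma$ is an embedding. For $j=3$ this is $\mathcal N_3$. For $j=1$ it is a torsor over $\mathcal N_1$ under the connected solvable group $\operatorname{Aut}A$, so it is birational to $\mathcal N_1\times\mathbb P^2$.

The triples $(\mathbb P^7,\alpha,Z)$, with $\alpha$ and $Z$ on $G\cap\mathbb P^7$, form an irreducible variety of dimension $56+3+5=64$. It maps to $\operatorname{Hom}(\operatorname{Spec}A,G)\times\operatorname{Sym}^5G$, which is irreducible of dimension $24+40=64$. By (2.1) the scheme $E+Z$ spans the $\mathbb P^7$, so this map is birational.

A morphism $\operatorname{Spec}A\to G$ is given by a linear map $V\to A^2$ whose image generates $A^2$, up to $\operatorname{GL}_2(A)$. For a general morphism this linear map is bijective, which proves the second assertion. It also shows that $\operatorname{GL}(V)$ has a dense orbit in $\operatorname{Hom}(\operatorname{Spec}A,G)$, with stabilizer $\operatorname{GL}_2(A)$. Identifying $V$ with $A^2$, we get
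$$
\mathcal N_A\approx\operatorname{Sym}^5G/\operatorname{GL}_2(A).
$$

Let $e\in A$ be $\epsilon^2$ or $(1,0,0)$ respectively. Let $\tau\colon A\to\mathbb C$ be the coefficient of $\epsilon^2$ or the sum of the coordinates. Then $eA=\mathbb Ce$, $\tau(e)=1$, and the form $(a,b)\mapsto\tau(ab)$ is non-degenerate.

The plane $P=eA^2$ is $\operatorname{GL}_2(A)$-invariant. The projections $A^2\to P$ form an affine space $\Pi$ of dimension $8$, which is an open subset of $G$. The group $\operatorname{GL}_2(A)$ acts on $\Pi$ by conjugation, hence by affine maps. So the barycentre $\operatorname{Sym}^5\Pi\to\Pi$ is equivariant.

Consider the projection $\pi_0(a_1,a_2)=(\tau(a_1)e,\tau(a_2)e)$. Since $\tau$ is non-degenerate, its stabilizer consists of the constant matrices. Its orbit thus has dimension $12-4=8$ and is dense. Restricting to the fibre of the barycentre over $\pi_0$, we obtain
$$
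\mathcal N_A\approx(\mathfrak{gl}_2\otimes \mathrm{St})^{\oplus2}/(\operatorname{PGL}_2\times\mathfrak S_5),
$$
where $\mathrm{St}$ is the standard four-dimensional representation of $\mathfrak S_5$.

This representation is $\mathrm{St}^{\oplus2}\oplus(\mathfrak{sl}_2\otimes\mathrm{St})^{\oplus2}$, and $\mathfrak S_5$ acts generically freely on the first copy of $\mathrm{St}$. By Hilbert's Theorem 90, $\mathrm{St}\otimes\mathbb C(\mathrm{St})$ has an invariant basis. So the quotient by $\mathfrak S_5$ is $\operatorname{PGL}_2$-equivariantly birational to
$$
(\mathrm{St}/\mathfrak S_5)\times\mathbb C^4\times\mathfrak{sl}_2^{\oplus8}\cong\mathbb C^8\times\mathfrak{sl}_2^{\oplus8}.
$$
Finally, $\operatorname{PGL}_2$ acts generically freely on $\mathfrak{sl}_2^{\oplus2}$ with quotient $\mathbb C^3$. The no-name lemma ([Do], Section 4) shows that $\mathcal N_A$ is rational. ∎

**Proposition 2.2.** *For general $(\Gamma,E)$, and for both values of $j$, the multiplication map $\operatorname{Sym}^2H^0(M)\to H^0(M^2)$ is an isomorphism.*

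*Proof.* Both spaces have dimension $15$. Suppose that a non-zero class in $H^0(M^2)^*=\operatorname{Ext}^1(M,\mathcal O(E))$ annihilates the image. It defines a non-split extension
$$
0\longrightarrow\mathcal O_\Gamma(E)\longrightarrow F\longrightarrow M\longrightarrow0
$$
in which all sections of $M$ lift. Thus $\det F=\omega_\Gamma$ and $h^0(F)=6$.

We check that $F$ is stable. Let $B\subseteq F$ be a line subbundle of degree at least $7$. The map $B\to M$ is non-zero and is not an isomorphism. Hence $\deg B\le10$ and $\omega_\Gamma\otimes B^{-1}(-E)$ is effective. We therefore have
$$
h^1(B)\ge1,\qquad 0\le h^0(B)-h^1(B)\le3,\qquad h^0(B)+h^1(B)\ge h^0(F)=6 .
$$
The Brill–Noether theorem gives $h^0(B)h^1(B)\le8$. So $h^0(B)=4$ and $h^1(B)=2$, and $\omega_\Gamma\otimes B^{-1}$ is a $g^1_5$ with a divisor containing $E$. This has been excluded.

By Mukai's theorem $F\cong\mathcal E|_\Gamma$. But $F$ has a non-zero section vanishing on $E$, contrary to Proposition 2.1. ∎

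## 3. From genus 8 to genus 12

Let $(\Gamma,E,Z)$ satisfy (2.1) and the conclusion of Proposition 2.2. Glue a smooth rational curve $\ell$ to $\Gamma$ at the five points of $Z$. This gives a curve $C_0=\Gamma\cup\ell$ of genus $12$. Let $D$ be a curvilinear effective divisor on $C_0$ which restricts to $E$ on $\Gamma$ and to a divisor $D_\ell$ of degree $2$ on $\ell$.

**Lemma 3.1.** *The pair $(C_0,D)$ is admissible. There are coordinates $u,v,x_1,\dots,x_5$ on $\mathbb P^6$ such that $\ell$ is the line $x_1=\dots=x_5=0$ and the space of quadrics through $C_0$ has a basis*
$$
Q_i=x_iw_i-c_i(x_1,\dots,x_5),\qquad i=1,\dots,5 .
$$
*Here $w_i$ is a non-zero linear form in $u,v$ vanishing at $z_i\in\ell$.*

*Proof.* A section of $\mathcal O(D)$ vanishing on $\Gamma$ has five zeros on $\ell$, so it is zero. Since $h^0(E)=1$, we get $h^0(\mathcal O(D))=1$. By Riemann–Roch, $L=\omega_{C_0}(-D)$ has seven sections.

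The bundle $L$ restricts to $M(Z)$ on $\Gamma$ and to $\mathcal O(1)$ on $\ell$. Its sections vanishing on $\ell$ form the five-dimensional space $H^0(M)$. So $H^0(L)\to H^0(\mathcal O_\ell(1))$ is onto. As $M$ is very ample, $H^0(M)$ generates $I_\ell\otimes L$ and embeds $\Gamma\setminus Z$. It follows that $L$ is very ample.

By (2.1) there is a basis $x_1,\dots,x_5$ of $H^0(M)$ such that $x_i$ vanishes at $z_k$ exactly when $k\neq i$. Complete it by $u,v$ to a basis of $H^0(L)$. On $\Gamma$ we regard $u,v$ as rational sections of $M$ with at most simple poles along $Z$.

A quadric containing $\ell$ has the form $\sum x_iy_i-c(x)$ with $y_i\in\langle u,v\rangle$. Given the $y_i$, Proposition 2.2 shows that $c$ can be chosen so that this quadric contains $\Gamma$ if and only if $\sum x_iy_i$ has no poles. In that case $c$ is unique. There is no pole at $z_i$ exactly when $y_i$ is a multiple of $w_i$. ∎

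**Lemma 3.2.** *A general four-dimensional subspace $\Lambda\subseteq\langle Q_1,\dots,Q_5\rangle$ cuts out a carrier $S$ of $(C_0,D)$ which is smooth along $\ell$.*

*Proof.* Along $\ell$ we have $dQ_i=w_i\,dx_i$. So the only quadrics of the system which are singular somewhere on $\ell$ are the five $Q_i$, and a general $\Lambda$ contains none of them. It remains to show that the base locus of the $Q_i$ has dimension at most $2$, since four general members then form a regular sequence.

Suppose that the base locus contains an irreducible threefold $Y$. The differentials $dQ_i$ have rank at least $4$ along $\ell$, so $Y\cap\ell=\emptyset$. Projection from $\ell$ therefore maps $Y$ onto an irreducible hypersurface $T=\{f=0\}\subseteq\mathbb P^4$.

Where $x_ix_k\ne0$ with $i\ne k$, we have $w_i=c_i/x_i$ and $w_k=c_k/x_k$ on $Y$, and $w_i,w_k$ span $\langle u,v\rangle$. Hence $u|_Y$ and $v|_Y$ come from sections of $\mathcal O_T(1)$ defined away from the five coordinate points. Since $T$ is a three-dimensional hypersurface, such sections are restrictions of linear forms.

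Subtract these forms from $u$ and $v$. This changes the $c_i$ but not the shape of the $Q_i$, and now $u=v=0$ on $Y$. So $c_i=fg_i$ for some forms $g_i$. We have $c_i\neq0$, because $x_iw_i$ does not vanish identically on $\Gamma$. Thus $d=\deg f$ is $1$ or $2$, and on $\Gamma$
$$
w_i/f=g_i/x_i,\qquad i=1,\dots,5 .
$$

At a point of $\Gamma\setminus Z$ at least two of the $x_i$ are non-zero, because $|M|$ is an embedding which sends $Z$ to the coordinate points. So $u/f$ and $v/f$ are regular there. At $z_k$ the section $x_k$ is non-zero and some other $x_i$ has a simple zero. So $u/f$ and $v/f$ have at most a simple pole at $z_k$.

We have found two independent sections of $M^{1-d}(Z)$. For $d=1$ this contradicts $h^0(E+Z)=1$, and for $d=2$ the bundle has negative degree. ∎

Proposition 1.2 now gives smooth curves $C_t\subseteq S$ of genus $12$. We keep its notation.

**Lemma 3.3.** *For general $t$, the space of quadrics containing $C_t\cup\ell$ is $\Lambda$. The curve $C_0$ is the only member of the pencil which contains $\ell$.*

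*Proof.* The space $H^0(I(2))$ is spanned by the restriction of any $Q\in\langle Q_1,\dots,Q_5\rangle\setminus\Lambda$. Hence the quadrics through $C_t$ are spanned, modulo $\Lambda$, by $\varphi_t(Q)$.

At a point of $\ell\setminus Z$ the five $dQ_i$ are independent, so $Q$ generates $I$ there. If the point is not in $D$, then $\psi(Q)$ does not vanish at it, by Proposition 1.2(3). Both assertions follow. ∎

Put $\mathcal M'_{12,k}=\mathcal M_{12,k}$ for $2\le k\le5$, and $\mathcal M'_{12,6}=\mathcal M_{12,6}/\mathfrak S_2$, where $\mathfrak S_2$ exchanges two of the points.

**Proposition 3.4.** *The variety $\mathcal M'_{12,k}$ is rational for $2\le k\le6$.*

*Proof.* Let $\mathcal Y_k$ parametrize the pairs $(C_0,D)$ with $D$ disjoint from the nodes and of the type shown below. The points of $D$ are labelled, except that $p_1,p_2$ are unordered for $k=6$.

| $k$ | $D_\ell$ | $E$ | $\dim\mathcal Y_k$ |
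|---|---|---|---|
| $2$ | $2p$ | $3q$ | $30$ |
| $3$ | $p_1+p_2$ | $3q$ | $31$ |
| $4$ | $2p$ | $q_1+q_2+q_3$ | $32$ |
| $5,6$ | $p_1+p_2$ | $q_1+q_2+q_3$ | $33$ |

Over the generic point of $\mathcal N_j$, the ways of attaching $\ell$ form a twisted form of $\mathcal M_{0,5}$. This is an open subset of a quintic del Pezzo surface, which is rational over any field by the theorem of Enriques and Swinnerton-Dyer [SD]. The curve $\ell$ has a divisor of odd degree, so it is a projective line over the resulting field. Thus the choice of $D_\ell$ is rational as well. It follows that $\mathcal Y_k\approx\mathcal N_j\times\mathbb P^r$ with $r\in\{3,4\}$. By Proposition 2.1, $\mathcal Y_k$ is rational.

The choices of $\Lambda$ and of a member of the pencil give a variety $\mathcal Z_k\approx\mathcal Y_k\times\mathbb P^4\times\mathbb P^1$. For $k\le 5$, marking the support of $D$ on $C_t$ defines a rational map $\mathcal Z_k\dashrightarrow\mathcal M_{12,k}$ between varieties of dimension $33+k$.

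This map is generically injective. Indeed, the pointed curve determines $D$, hence the embedding in $\mathbb P^6$, hence the line $\ell$ spanned by $D_\ell$. By Lemma 3.3 it then determines $\Lambda$, the pencil and $C_0$. So $\mathcal M_{12,k}\approx\mathcal Z_k$.

The same argument gives $\mathcal Z_6\approx\mathcal M_{12,5}/\mathfrak S_2$. Thus $\mathcal M'_{12,6}$ is birational to the variety of data $(C_0,D,\Lambda,C_t,s)$ with $s\in C_t$. Forgetting $\Lambda$ and $C_t$ maps this variety to the bundle over $\mathcal Y_6$ whose fibre is the ambient $\mathbb P^6$. Both have dimension $39$.

A quadric $Q$ as in Lemma 3.3 cuts out $\ell$ on $S$ near $p_1\in C_t$, so it does not vanish at a general $s\in C_t$. Hence $\Lambda$ is the space of quadrics through $C_0$ and $s$, and $C_t$ is the only member of the pencil through $s$. Therefore $\mathcal M'_{12,6}\approx\mathcal Y_6\times\mathbb P^6$. ∎

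We shall also need one more degenerate case of the construction.

**Corollary 3.5.** *There is a smooth curve $C$ of genus $12$ with distinct points $x,y$ such that $(C,4x+y)$ is admissible, and the quadrics containing $C$ and the line $\langle x,y\rangle$ form a four-dimensional space which cuts out a surface smooth at $x$.*

*Proof.* Take $E=3z_1$ and $D_\ell=z_1+y$ with $y\in\ell\setminus Z$. At the node $z_1$ let $D$ have equation $\xi^3+\eta=0$, where $\xi,\eta$ are coordinates on $\Gamma$ and $\ell$. Then $D$ is curvilinear, and it has length $4$ at $z_1$. On a smooth member $C_t$ it is the divisor $4x+y$ with $x=z_1$, and $\langle x,y\rangle=\ell$. Now apply Lemmas 3.2 and 3.3. ∎

## 4. The rationality of $\mathcal M_{13,n}$ for $1\le n\le5$

Fix $n$ with $1\le n\le 5$ and put $a=7-n\ge2$. Let $\mathcal B_n$ parametrize the pairs $(X_0,D)$ of the following kind.

- The curve $X_0$ has genus $13$. It is obtained from a smooth curve $C$ of genus $12$ by identifying two points $x,y$ to a node $p_1$.
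- The divisor is $D=D_1+p_2+\dots+p_n$, where $p_2,\dots,p_n$ are distinct labelled smooth points.
- The divisor $D_1$ is supported at $p_1$ and has equation $\xi^{a-1}+c\eta=0$ with $c\neq0$, where $\xi,\eta$ are coordinates at $x,y$.

Thus $D_1$ is an arbitrary effective divisor pulling back to $(a-1)x+y$. It is curvilinear of length $a$.

**Lemma 4.1.** *The variety $\mathcal B_n$ is irreducible and birational to $\mathcal M'_{12,n+1}\times\mathbb P^1$.*

*Proof.* If $a\ge3$, then $D_1$ distinguishes $x$ from $y$, and the choices of $D_1$ form a $\mathbb C^*$-torsor over $\mathcal M_{12,n+1}$. If $a=2$, the pair $\{x,y\}$ is unordered. In that case $D_1$ is a point of the projectivized tangent plane at the node, different from the two branch directions. ∎

**Lemma 4.2.** *A general pair $(X_0,D)\in\mathcal B_n$ is admissible and lies on exactly four independent quadrics, which cut out a carrier.*

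*Proof.* An admissible pair in $\mathcal B_n$ has degree $18$, so it lies on at least $28-24=4$ independent quadrics. The stated conditions are therefore open, and one example suffices.

Consider the data $(C,x,y,F)$, where $C$ is smooth of genus $12$, $x\ne y$, and $F$ is an effective divisor of degree $4$. We impose the following condition.

$(*)$ *The pair $(C,F+y)$ is admissible, and the quadrics through $C\cup\langle x,y\rangle$ form a four-dimensional space which cuts out a surface smooth at $x$.*

If $(C,F+y)$ is admissible, then $C$ lies on at least $28-23=5$ independent quadrics, and at least four of them contain the secant line. So $(*)$ is open. By Corollary 3.5 it holds for some data with $F=4x$. Hence it holds for general data with
$$
F=(a-2)x+p_2+\dots+p_n .
$$
Fix such data. Some quadric contains $C$ but not $\langle x,y\rangle$, so the line meets $C$ scheme-theoretically in $x+y$.

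Blow up the point $(y,0)$ of $C\times\mathbb A^1$, and call $\ell$ the exceptional curve. Glue $\{x\}\times\mathbb A^1$ to the strict transform of $\{y\}\times\mathbb A^1$. We obtain a flat family of curves over $\mathbb A^1$. Its fibre over $b\neq0$ is $X_0$, and its fibre over $0$ is $C\cup\ell$, with nodes at $x$ and $y$.

The pull-back of $\omega_C(-F)$, twisted by $-\ell$, is trivial along the two glued sections. Choosing an identification, we descend it to a line bundle $\mathcal L$ on the family. Its restriction $\mathcal L_0$ is $\omega_C(-F-y)$ on $C$ and $\mathcal O(1)$ on $\ell$. So $\mathcal L_0$ has seven sections and embeds the special fibre as $C\cup\langle x,y\rangle$.

For $b\ne0$ the bundle $\mathcal L_b$ has seven sections as well. Indeed $h^0(\omega_C(-F))=8$, and the gluing imposes one condition because some section vanishes at $y$ but not at $x$. Thus we get a family of maps to $\mathbb P^6$. By $(*)$ and semicontinuity, a general $\mathcal L_b$ embeds $X_0$ on exactly four independent quadrics, and these cut out a surface which is smooth at the node.

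Finally, $\omega_{X_0}\otimes\mathcal L_b^{-1}$ pulls back to $\mathcal O_C(F+x+y)$. The tautological section of this bundle vanishes at $x$ and at $y$, so it descends to $X_0$. Its zero divisor $D$ satisfies $\mathcal L_b=\omega_{X_0}(-D)$ and $(X_0,D)\in\mathcal B_n$. By Riemann–Roch, $h^0(\mathcal O(D))=1$. ∎

**Proposition 4.3.** *For $1\le n\le5$ we have $\mathcal M_{13,n}\approx\mathcal M'_{12,n+1}\times\mathbb P^2$.*

*Proof.* Apply Proposition 1.2 to a general $(X_0,D)\in\mathcal B_n$ and its unique carrier $S$. The general member $X_t$ of the pencil is smooth of genus $13$, and on it
$$
D=ap_1+p_2+\dots+p_n .
$$
This defines a rational map $\mathcal B_n\times\mathbb P^1\dashrightarrow\mathcal M_{13,n}$. Both sides have dimension $36+n$. By Lemma 4.1 it suffices to show that the map is generically injective.

The pointed curve $(X_t,p_1,\dots,p_n)$ determines $D$, and so it determines the embedding in $\mathbb P^6$. By Proposition 1.2(1), the ideal of $X_t$ in $S$ is isomorphic to that of $X_0$, which has no sections of degree $2$. Hence $S$ is the intersection of all quadrics through $X_t$. By Remark 1.3 the pencil is determined too.

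The surface $S$ is smooth at $p_1$, and there the pencil is spanned by local equations $f$ and $h$. We have $df(p_1)=0$, and $dh(p_1)\neq0$ because $D$ is curvilinear. So $X_0$ is the only member which is singular at $p_1$. Thus we recover $(X_0,D)$ together with the member $X_t$ of its pencil. ∎

We can now prove our main result.

**Theorem A.** *The moduli space $\mathcal M_{13,n}$ is rational for $1\le n\le5$.*

*Proof.* Combine Propositions 3.4 and 4.3. ∎

*Comments to Section 4.* The argument stops in three places.

- For $n=0$ there is no natural divisor of degree $6$, and we obtain no rationality statement for $\mathcal M_{13}$ itself.
- For $n=6$ the divisor $D$ is reduced, so no member of the pencil is forced to be singular at a marked point. We do not know whether $\mathcal M_{13,6}$ is rational.
- In genus $14$ one needs $\deg D=7$, and the expected number of quadrics drops to three.

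## 5. The uniruledness of $\mathcal M_{13,6}$ and of $\mathcal M_{15,3}$

**Theorem B for $g=13$.** *The moduli space $\mathcal M_{13,6}$ is uniruled.*

*Proof.* Let $\mathcal C^6\approx\mathcal M_{13,6}$ be the sixfold fibre product of the universal curve, so that the points may coincide. Consider the locus where $(X,p_1+\dots+p_6)$ is admissible and lies on exactly four independent quadrics, which cut out a surface. This locus is open. By Section 4 with $n=5$, it contains the general point of a diagonal.

For each point of this locus, Proposition 1.2 gives a rational curve $t\mapsto(X_t,p_1,\dots,p_6)$ through it, and these curves vary algebraically. At a general point of the diagonal the curve is non-constant, by the proof of Proposition 4.3. Hence it is non-constant at a general point of $\mathcal C^6$. ∎

We turn to genus $15$. We use the following construction of Bruno and Verra [B–V], in the form given in Sections 2 and 3 of [F–V].

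*Let $C$ be general of genus $15$ and let $A\in W^1_9(C)$ be general. Then $|\omega_C\otimes A^{-1}|$ embeds $C$ in a smooth intersection $S$ of four quadrics in $\mathbb P^6$, with $\mathcal O_C(C)=A$. A general divisor of $|A|$ is reduced. It is the base locus of a pencil in $|\mathcal O_S(C)|$ all of whose members are integral nodal curves.*

The triples consisting of $C$, $A$ and a divisor of $|A|$ form an irreducible variety of dimension $44=\dim\mathcal M_{15,2}$. So, for a general $(C,x,y)\in\mathcal M_{15,2}$, the statement applies to every divisor $x+y+F$ of a $g^1_9$. Let $\Sigma\subseteq C$ be the union of all these divisors $F$.

**Lemma 5.1.** *The set $\Sigma$ has at least $35$ points.*

*Proof.* The locus $C^1_9$ in the ninth symmetric product of $C$ is a reduced surface of class $\theta^7/7!-\eta\,\theta^6/6!$. Here $\eta$ is the class of the divisors through a fixed point ([A–C–G–H], Chapter VII, §5). Intersecting with $\eta^2$, we find
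$$
\binom{15}7-\binom{15}6=1430
$$
distinct divisors $D_i=x+y+F_i$.

We claim that two different $F_i$ share at most three points. Otherwise the union of $D_i$ and $D_k$ defines a line bundle $N$ of degree at most $12$ with $h^0(N)\ge3$. By the Brill–Noether theorem, $N$ is one of the finitely many $g^2_{12}$'s of $C$. Each of these maps $C$ birationally onto a plane curve, and $|D_i|$ is the projection from a singular point of that curve. So $|D_i|$ belongs to a finite set of pencils which does not depend on $x$ and $y$. This is impossible for general $x,y$.

The claim gives $\binom{\#\Sigma}{4}\ge1430\binom74=50050>\binom{34}4$. ∎

**Theorem B for $g=15$.** *The moduli space $\mathcal M_{15,3}$ is uniruled.*

*Proof.* We work on the smooth stack $\overline{\mathcal M}_{15,3}$, which is the universal curve over $\overline{\mathcal M}_{15,2}$. Let $T$ be its tangent bundle and $K$ its canonical class. By [B–D–P–P] it suffices to show that $K$ is not pseudoeffective. Indeed, the same then holds for the canonical class of any resolution of the coarse space.

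The pencil with base locus $x+y+F_i$ defines a rational curve $R$ in $\overline{\mathcal M}_{15,2}$. It is non-constant because the marked sections have self-intersection $-1$. It passes through a general point, so it is free: the pull-back of the tangent bundle is nef of degree at least $2$.

Each $z\in F_i$ gives a further section of self-intersection $-1$. This is a lift $R_z\colon\mathbb P^1\to\overline{\mathcal M}_{15,3}$ through $(C,x,y,z)$, with an exact sequence
$$
0\longrightarrow\mathcal O(-1)\longrightarrow R_z^*T\longrightarrow R^*T_{\overline{\mathcal M}_{15,2}}\longrightarrow0 .
$$
Hence $K\cdot R_z\le-1$, and every summand of $R_z^*T^\vee$ has degree at most $1$.

Fix an ample class $H$. The curves $R_z$ form finitely many families, so $H\cdot R_z\le b$ for some constant $b$. Suppose that $K$ is pseudoeffective. Then for every $k>0$ some multiple $m(kK+H)$ has a non-zero section $\sigma$. Choose $(C,x,y)$ general, so that $\sigma$ does not vanish identically on the fibre $C$ over it.

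Let $\mu$ be the multiplicity of $\sigma$ at a general point of $R_z$. The leading term of $\sigma$ is a non-zero section of
$$
\operatorname{Sym}^\mu(R_z^*T^\vee)\otimes R_z^*\mathcal O\big(m(kK+H)\big).
$$
It follows that $\mu\ge m(k-b)$. So $\sigma|_C$ vanishes to order at least $m(k-b)$ at every point of $\Sigma$. Since $K\cdot C=28$, Lemma 5.1 gives
$$
28k+H\cdot C\ge35(k-b).
$$
This is false for large $k$. ∎
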